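\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ext}{Ext}

\title{Rigidity of quantum curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract}

Commuting differential operators of coprime orders $p,q$ are quantized by replacing $[P,Q]=0$ with the string equation $[P,Q]=\hbar$. We prove that the Painlev\'e property leaves no other choice.

Add to the commutativity equations arbitrary terms of lower weight, with arbitrary holomorphic coefficients. If the solutions of the new system have no movable branch points, then a change of variables turns it into a string equation. The same holds if the dominant terms are slightly perturbed. No Lax pair, Hamiltonian structure or commuting flow is assumed. This solves Painlev\'e's classification problem for these dominant terms in all orders $(p-1)(q-1)$.

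\section{Introduction}

A quantum curve in the sense of Schwarz \cite{Sch} is a pair of ordinary differential operators satisfying the string equation $[P,Q]=\hbar$ of Douglas \cite{Dou}. For $\hbar=0$ such a pair is described by a sheaf on an algebraic curve \cite{Kr}, \cite{Mum}. Schwarz shows that for coprime orders the moduli space of pairs is the same for all $\hbar$, and uses this to quantize commuting pairs. His construction takes the relation $[P,Q]=\hbar$ as given. One can ask whether anything forces this relation.

Both $[P,Q]=0$ and $[P,Q]=\hbar$ are systems of nonlinear ordinary differential equations for the coefficients of the operators. Both have the Painlev\'e property: their solutions have no movable branch points. Our aim is to prove that this property alone singles out quantum curves among the perturbations of the commutativity equations (Theorem \ref{main}).

For example, let $R_j[u]=\operatorname{res}(\partial^2+u)^{j-1/2}$ be the Lenard polynomials, and give $u^{(i)}$ the weight $i+2$. Consider an equation of order $2g$,
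\begin{equation}\label{lenard}
R_{g+1}[u]=H(x,u,u',\dots,u^{(2g-1)}),
\end{equation}
where $H$ is a polynomial of weight at most $2g+1$ with coefficients holomorphic in $x$. We show that (\ref{lenard}) has the Painlev\'e property exactly when a point transformation reduces it to
\begin{equation}\label{PI}
R_{g+1}[u]+\sum_{j=1}^{g-1}b_jR_j[u]=ax+b
\end{equation}
with constant $a,b,b_j$. These equations form the first Painlev\'e hierarchy, together with its autonomous limits.

For $g=1$ this is Painlev\'e's derivation of his first equation \cite{Pa}. For $g=2$ it is the case F-V of Cosgrove's classification \cite{Co}; see also \cite{MJ}. These works solve the compatibility conditions for Laurent solutions one equation at a time. In arbitrary order there is a classification of quadratic equations \cite{So} and a general theory of Laurent solutions of quasi-homogeneous systems \cite{Ch}. We know of no earlier classification in all orders for the dominant terms considered here, even when $q=2$.

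We do not solve the compatibility conditions. We interpret their solutions as deformations of the compactified Jacobian of the family of spectral curves, and we compute these deformations with Arinkin's Fourier--Mukai transform \cite{Ar}. Several ideas are borrowed. The rescaling in Section 5 is Painlev\'e's method of a small parameter. The relation between Laurent solutions and theta divisors was developed in \cite{AvM}. For the classical Painlev\'e equations, time is treated as a Kodaira--Spencer class in \cite{STT}. The computation of deformations of a moduli space from its universal sheaf goes back to \cite{NR}, and Arinkin's transform was applied to universal sheaves on K3 surfaces in \cite{ADM}.

We treat scalar differential operators of coprime orders. We do not classify systems whose dominant terms are far from those of $[P,Q]=0$.

\section{Companion matrices. String equation.}

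Fix coprime integers $p,q\geq2$ and put $N=p+q$, $g=(p-1)(q-1)/2$. Let $\Gamma\ni0$ be the semigroup generated by $p$ and $q$. The positive integers outside $\Gamma$ are called gaps. There are $g$ of them, and the largest is $2g-1=pq-N$. An integer $j$ lies in $\Gamma$ if and only if $2g-1-j$ does not. It follows that
\begin{equation}\label{semi}
j+p,\ j+q\in\Gamma\quad\Longleftrightarrow\quad j\in\Gamma\ \text{ or }\ j=2g-1 .
\end{equation}
We give variables $\lambda,\mu$ the weights $q,p$. For $j\in\Gamma$ let $m_j$ be the unique monomial of weight $j$ whose degree in $\mu$ is less than $q$.

Let $e_{ij}$ be the $q\times q$ matrix units, and give $\lambda^le_{ij}$ the degree $ql+j-i$. The matrix $\Lambda=\sum_{i<q} e_{i,i+1}+\lambda e_{q1}$ has degree $1$, and $\Lambda^q=\lambda$.

Let $Q=\partial^q+u_2\partial^{q-2}+\dots+u_q$, and let $P$ be monic of order $p$. Let $\lambda$ act on differential operators as right multiplication by $Q$. In the basis $e=(1,\partial,\dots,\partial^{q-1})^t$ we write $\partial e=Ue$ and $eP=Me$. The polynomial matrix $M(\lambda)$ is a version of the companion matrix of \cite{Sch}, taken at the point $x$. We have
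$$M=\Lambda^p+\text{terms of lower degree},\qquad U=\Lambda+U_0,$$
where $U_0$ is lower triangular, traceless and independent of $\lambda$. Computing $\partial eP$ in two ways, we see that $[P,Q]=\hbar$ becomes
\begin{equation}\label{lax}
\frac{dM}{dx}=[U,M]-\hbar e_{q1}.
\end{equation}
Conversely, every solution of (\ref{lax}) with $M,U$ of this form comes from a pair $(P,Q)$, because a lower unitriangular gauge transformation brings $U$ to companion form.

Let $\cM$ be the space of such matrices $M$ modulo conjugation by constant lower unitriangular matrices. Only polynomials in $\Lambda$ commute with $\Lambda^p$, so $A\mapsto[A,\Lambda^p]$ is injective on constant strictly lower triangular matrices. Choose a graded complement $\mathfrak s$ to its image among the polynomial matrices of degree less than $p$. Then $\cM$ is the affine space $\Lambda^p+\mathfrak s$, of dimension $pq$. We give the coordinates on the component of degree $d$ the weight $p-d>0$. The requirement that the right side of (\ref{lax}) lie in $\mathfrak s$ determines $U_0$ degree by degree. Thus (\ref{lax}) is a polynomial vector field on $\cM$, depending linearly on $\hbar$.

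The characteristic polynomial of $M$ has the form
\begin{equation}\label{F}
F=\det(\mu-M)=\mu^q-\lambda^p+\sum_{n=1}^{N-1}t_n\,m_{2g-1+n}+\sum_{n\text{ gap}}h_n\,m_{2g-1-n}.
\end{equation}
Here $t_n$ has weight $N-n$ and $h_n$ has weight $N+n$. The adjugate of $\mu-\Lambda^p$ is $\sum_{j<q}\mu^{q-1-j}\Lambda^{pj}$. This formula shows that every $t_n$ has nonzero differential at $\Lambda^p$. Hence the $t_n$ can be completed to homogeneous coordinates on $\cM$ by functions $y_1,\dots,y_{2g}$ of some weights $w_i>0$. The same formula shows that along (\ref{lax})
$$\frac{dF}{dx}=\hbar\operatorname{adj}(\mu-M)_{1q}=\hbar\,m_{2g}+\text{monomials of lower weight}.$$
So the string equation takes the form
\begin{equation}\label{string}
\frac{dy}{dx}=D(t)+\hbar E(t),\qquad t_1=\hbar x+\text{const},\qquad t_2,\dots,t_{N-1}\ \text{constant},
\end{equation}
where $D(t),E(t)$ are polynomial vector fields on $Z=\C^{2g}$.

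We give $\partial/\partial y_i$ the weight $-w_i$. Let $\cV_w$ be the finite-dimensional space of polynomial vector fields of weight $w$ on $Z$; it is zero for $w\ll0$. If the weights of the $t_n$ are counted, $D(t)$ has weight $1$ and $E(t)$ has weight $1-N$. We write
$$D=D(0)\in\cV_1,\quad E=E(0)\in\cV_{1-N},\quad \zeta_n=\frac{\partial D}{\partial t_n}(0)\in\cV_{n+1-N},\quad \cE=\sum w_iy_i\frac{\partial}{\partial y_i}\in\cV_0 .$$
The system $dy/dx=D$ is the equation $[P,Q]=0$ with all the constants $t_n$ equal to zero.

The next theorem is known: the string equation is isomonodromic \cite{Mo}, \cite{BS}, and the usual argument \cite{Mal} applies.

\begin{thm}\label{mero}
All solutions of (\ref{string}) are meromorphic on $\C$.
\end{thm}

We recall the proof. Put $\nabla=\partial_\lambda-(q\lambda)^{-1}\operatorname{diag}(0,\dots,q-1)$, so that $[\nabla,\Lambda]=\Lambda^{1-q}/q$. Let $M$ be the initial value at $x=0$. Since $\Lambda^p$ has distinct eigenvalues, there are formal series $G=1+(\text{terms of negative degree})$ and $b(\Lambda)$ such that
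$$\hbar\partial_\lambda+M=G\,(\hbar\nabla+b(\Lambda))\,G^{-1}.$$
For $\hbar=0$ they converge. For $\hbar\ne0$ one can take $b$ to be a Laurent polynomial, and the identity holds with holomorphic matrices $G_j$ asymptotic to $G$ in sectors covering a neighborhood of $\infty$ \cite{Wa}. On narrow overlaps in generic directions $G_i^{-1}G_j-1=O(\exp(-c|\lambda|^{N/q}))$. These differences stay exponentially small after conjugation by $e^{x\Lambda}$.

By the Malgrange--Sibuya theorem with parameters \cite{Mal}, the matrices $e^{x\Lambda}G_j^{-1}$ therefore define a holomorphic family of vector bundles on $\mathbb P^1$, parametrized by $x\in\C$. It is trivial at $x=0$, so it has a trivialization meromorphic in $x$. This means that $e^{x\Lambda}G_j^{-1}=G_{j,x}^{-1}Y_x$, where $Y_x$ is entire and invertible in $\lambda$, and the $G_{j,x}$ have a common asymptotic series of the same form as $G$. Now
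$$Y_x(\hbar\partial_\lambda+M)Y_x^{-1}=G_{j,x}\Big(\hbar\nabla+b(\Lambda)-\frac{\hbar x}{q}\Lambda^{1-q}\Big)G_{j,x}^{-1}.$$
Write this operator as $\hbar\partial_\lambda+M(x)$ and put $U=(\partial_xY_x)Y_x^{-1}$. By Liouville's theorem $M(x)$ and $U$ are polynomial matrices of the required form. They satisfy (\ref{lax}). \qed

\medskip
Now consider an arbitrary system
\begin{equation}\label{sys}
\frac{dy}{dx}=V(x)=V_1(x)+V_0(x)+V_{-1}(x)+\cdots,\qquad V_w(x)\in\cV_w,
\end{equation}
holomorphic near a point $x_0$. We call $V_1$ its dominant part. We say that (\ref{sys}) has the {\it Painlev\'e property} near $x_0$ if there is a disc around $x_0$ in which no solution branches. In other words, a solution that continues holomorphically along a closed path in this disc returns to its initial value.

An {\it equivalence} is a local change of the variable $x$ together with a substitution $y_i\mapsto\tilde y_i(x,y)$. Here $\tilde y_i$ is a polynomial in $y$ of weight at most $w_i$ with holomorphic coefficients, and the inverse substitution has the same form. Equivalences preserve the form (\ref{sys}) and the Painlev\'e property. Our main result is the following.

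\begin{thm}\label{main}
There is a neighborhood $\mathcal U$ of $D$ in $\cV_1$ with the following property. A system (\ref{sys}) with $V_1(x_0)\in\mathcal U$ has the Painlev\'e property near $x_0$ if and only if it is equivalent near $x_0$ to a string equation (\ref{string}) for some $\hbar\in\C$. One can take $t_n=0$ for all $n\in\Gamma$.
\end{thm}

\begin{cor}
An equation (\ref{lenard}) has the Painlev\'e property near $x_0$ if and only if a local substitution $\tilde u=A(x)u+B(x)$, $\tilde x=\chi(x)$ reduces it to (\ref{PI}).
\end{cor}

Indeed, for $q=2$, $p=2g+1$ one can take $y=(u,u',\dots,u^{(2g-1)})$, and then the normal form of Theorem \ref{main} is (\ref{PI}). The only coordinate of weight at most $2$ is $u$, so every equivalence acts on $u$ in the stated way.

The ``if'' part of Theorem \ref{main} follows from Theorem \ref{mero}. The rest of the paper proves the ``only if'' part.

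\section{Spectral curves. Compactified Jacobian.}

Each curve $F=0$ of the form (\ref{F}) is completed by one smooth point $\infty$, where $\lambda=k^q$, $\mu=k^p+\cdots$ and $k^{-1}$ is a local parameter. The completed curve is integral, has planar singularities, and has arithmetic genus $g$. Let $\cX$ be the relative compactified Jacobian over the space of all $(t,h)$. It parametrizes torsion-free sheaves $I$ of rank one and degree zero. It is flat over the base, with irreducible fibers of dimension $g$ \cite{AIK}. The weights define an action of $\C^*$ on $\cX$.

Let $\Theta$ be the divisor on which $H^0(I((g-1)\infty))\neq0$. For $I\notin\Theta$ the sections of $I$ over the affine curve have a $\C[\lambda]$-basis with leading terms $k^g,\dots,k^{g+q-1}$. The matrix of $\mu$ in this basis is a point of $\cM$. We use three standard facts \cite{Mum}, \cite{Be}, \cite{SW}.
\begin{itemize}
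\item This construction identifies $\cX\setminus\Theta$ with $\cM$.
\item The field $D(t)$ extends regularly to $\cX$. Its flow is tensoring with the line bundle glued by $e^{xk}$ at $\infty$.
\item No orbit of this flow lies in $\Theta$ \cite[Proposition 8.6]{SW}.
\end{itemize}

From now on $t=0$ unless stated otherwise. Put $B=\operatorname{Spec}\C[h]$. Let $\cC\to B$ be the family of complete curves, $\cC^\circ$ its affine part, and $X\to B$ its compactified Jacobian. Thus $X\setminus\Theta=Z$. The fiber of $\cC$ at $h=0$ is the curve $C_0$ given by $\lambda=k^q$, $\mu=k^p$.

The curves of this family lie on a symplectic surface. Choose a Laurent monomial $\kappa$ in $\lambda,\mu$ of weight $-1$. Then $\kappa$ and $r=\mu^q/\lambda^p$ are coordinates on the torus $\lambda\mu\ne0$. Put $r=1+\sigma\kappa^{N+1}$, and glue the chart $\operatorname{Spec}\C[\kappa,\sigma,r^{-1}]$ to $\C^2$ along the torus. The resulting surface $S$ is an open subset of an iterated blow-up of a toric surface. It is the union of $\C^2$ and the line $S_\infty=\{\kappa=0\}$. In the new chart $d\lambda\wedge d\mu$ equals $\pm d\kappa\wedge d\sigma$ times a power of $r$. So it is a symplectic form of weight $N$ on $S$.

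The function $\kappa^{2g-2}F$ is regular in the new chart and equals $\sigma+h_1$ on $S_\infty$. Hence $\cC$ is a smooth divisor in $B\times S$, and $dF$ identifies its normal bundle with $\cO_{\cC}((2g-2)\infty)$. On each curve the sections of this bundle are spanned by the $m_j$ with $j\le2g-2$. They form exactly the tangent space to $B$, so $B$ is \'etale over the Hilbert scheme of curves in $S$.

A deformation of $I$ as a sheaf on $S$ is a module over its Fitting support, and this support is a deformation of the curve. Therefore $T_IX=\Ext^1_S(I,I)$. By Serre duality and Riemann--Roch this space has dimension $2+(2g-2)=2g$. Hence $X$ is smooth. We denote its tangent sheaf by $T$.

Let $\cF$ be the universal sheaf, regarded as a sheaf on $X\times S$, and let $\pi:X\times S\to X$ be the projection.

\begin{lem}\label{split}
The complex $K=R\pi_*R\mathcal Hom(\cF,\cF)$ is isomorphic to $\cO_X\oplus T[-1]\oplus\cO_X[-2]$. The generator of its second cohomology sheaf has weight $-N$.
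\end{lem}

The cohomology sheaves and the weight are given by the discussion above and Serre duality. To split $K$, let it act on the perfect complex $R\pi_*\cF(gS_\infty)$, which has rank $1$. The trace gives a retraction of $\cO_X\to K$. By the duality $K^\vee\simeq K[2]$ we also get a section of $K\to\cO_X[-2]$. \qed

\section{Deformations. Fourier--Mukai transform.}

A subscript $w$ will denote the component of weight $w$. In this section we prove the following theorem.

\begin{thm}\label{coh}
(a) The space $H^0(X,T)_w$ is zero for $w<0$. It is spanned by $\cE$ for $w=0$ and by $D$ for $w=1$.

(b) Let $n\leq N$ be an integer. The space $H^1(X,T)_{n-N}$ is zero unless $n=0$ or $n$ is a gap. In these cases its dimension is at most one.
\end{thm}

We use Arinkin's theorem \cite[Theorems A and C]{Ar} in its version for families; see also \cite[Theorem 0.2]{MSY}. It says that the direct image $\mathcal P$ of the Poincar\'e bundle, from the open set where one of the two sheaves is invertible, is a Cohen--Macaulay sheaf on $X\times_BX$, flat over both factors. The functor with kernel $\mathcal P$ is an autoequivalence of the derived category of $X$, and its inverse is also given by a kernel on $X\times_BX$. In particular it remains an equivalence on $X\times S$ and on $X\times\C^2$. The sheaf $\mathcal P$ is canonical, so the functor preserves weights.

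The Abel map $\alpha:\cC\to X$, $c\mapsto \mathcal I_c^\vee(-\infty)$, is a closed embedding \cite[Theorem 8.8]{AK}. The pullback of $\mathcal P$ to $\cC\times_BX$ is the universal sheaf, since both are maximal Cohen--Macaulay and they agree outside codimension two \cite[Section 4.1]{Ar}. Embed $\cC$ in $X\times S$ by $\alpha$ and the projection to $S$, and let $\cN$ be its normal bundle, of rank $g+1$. Then Arinkin's functor takes $\cO_{\cC}$ to $\cF$. Hence
\begin{equation}\label{FM}
\Ext^i_{X\times S}(\cF,\cF)=\Ext^i_{X\times S}(\cO_{\cC},\cO_{\cC}),\qquad
\Ext^1_{X\times\C^2}(\cF,\cF)=H^0(\cC^\circ,\cN).
\end{equation}
It also takes the structure sheaf of the zero section to $\cO_X$. This gives $H^1(X,\cO)=H^1(\cC,\cO)$.

The groups $\Ext(\cO_{\cC},\cO_{\cC})$ are computed by a spectral sequence with terms $H^i(\cC,\wedge^j\cN)$, where $i\le1$. Comparing with Lemma \ref{split}, we obtain
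\begin{align}
\dim H^0(X,T)_w&\leq\dim H^0(\cC,\cN)_w,\label{in0}\\
\dim H^1(X,T)_w+\dim H^0(X,\cO)_{w+N}&\leq\dim H^1(\cC,\cN)_w+\dim H^0(\cC,\wedge^2\cN)_w.\label{in1}
\end{align}

Let us describe $\cN$. Vector fields on $\C^2$ give sections of $\cN$ over $\cC^\circ$. The action of the Jacobian on $X$ gives a map $H^1(\cC,\cO)\to H^0(\cC,\cN)$. For a gap $n$ let $D_n\in H^1(\cC,\cO)$ be the element of the basis dual to the differentials $m_{2g-1-n}\,d\lambda/F_\mu$. It has weight $n$.

There is a map $\phi:\cN\to\cO_{\cC}((2g-2)\infty)$ to the normal bundle of $\cC$ in $B\times S$. It kills the $D_n$ and takes a vector field $\xi$ on $\C^2$ to $\xi(F)$. Away from the singular points of the curves, and in particular near $\infty$, we have an exact sequence
\begin{equation}\label{seq}
0\to\bigoplus_{n\text{ gap}}\cO D_n\to\cN\xrightarrow{\ \phi\ }\cO((2g-2)\infty)\to0 .
\end{equation}
The field $v=F_\mu\partial_\lambda-F_\lambda\partial_\mu$ is tangent to the curves and pairs to $1$ with $d\lambda/F_\mu$. On $C_0$ it equals $k^{2g}\partial_k$. The derivative of the Abel map is given by the holomorphic differentials. So, after a common change of sign of the $D_n$ if necessary, we have in $\cN$
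\begin{equation}\label{rel}
v=\sum_{n\text{ gap}}m_{2g-1-n}D_n .
\end{equation}

\begin{lem}\label{basis}
The sections $\partial_\lambda$, $\partial_\mu$ and $D_n$ with $n<2g-1$ form a basis of $\cN$ over $\cC^\circ$.
\end{lem}

The variety $\cC^\circ$ is an affine space with coordinates $\lambda,\mu$ and $h_n$, $n<2g-1$, all of positive weight. By the graded Nakayama lemma it suffices to prove independence at its origin $o$.

The vectors $\partial_\lambda,\partial_\mu$ are independent in $\cN_o$ because $\alpha$ is an immersion. These vectors and $T_o\cC$ have negative weights, while the $D_n$ have distinct positive weights. So it remains to see that $D_n$ does not vanish at $I=\alpha(o)$. The action at $I$ is the map
$$H^1(C_0,\cO)\to H^1(C_0,\mathcal End\,I)\subset\Ext^1_{C_0}(I,I).$$
The sheaf $\mathcal End\,I$ is the endomorphism sheaf of the ideal of the singular point. By (\ref{semi}) its quotient by $\cO$ is spanned by $k^{2g-1}$. Hence the kernel of the action has weight $2g-1$. \qed

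\medskip
We shall repeatedly use the following remark, which is clear for monomial fields:
\begin{equation}\label{plane}
\text{if $\xi\neq0$ is a polynomial vector field of weight $w$ on $\C^2$, then } w+N\in\Gamma\setminus\{0\}.
\end{equation}

\begin{lem}\label{l0}
The space $H^0(\cC,\cN)_w$ is zero for $w<0$ and has dimension at most one for $w=0,1$.
\end{lem}

The $h_n$ have weights greater than $N$. So by Lemma \ref{basis} a section of weight $w\le1$ is a vector field $\xi$ on $\C^2$, plus a multiple of $D_1$ if $w=1$ and $g>1$. Suppose $\xi\ne0$. On $C_0$ the function $\xi(F)$ is a multiple of $k^{2g-1+N+w}$, and $N+w>0$ by (\ref{plane}). Its pole has order at most $2g-2$, so it vanishes.

Thus $\xi$ is tangent to $C_0$ and restricts to $ck^{w+1}\partial_k$. Its coefficients have weights less than $pq$, so $c$ determines $\xi$; in particular $c\neq0$. Then $w+p,w+q\in\Gamma$. By (\ref{semi}), either $w=0$ or $w=g=1$. \qed

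\medskip
The last paragraph also shows that no nonzero field of negative weight is tangent to $C_0$.

\begin{lem}\label{l1}
Let $n\le N$. The space $H^1(\cC,\cN)_{n-N}$ is zero unless $n=0$ or $n$ is a gap, and its dimension is at most one.
\end{lem}

Since $\cC^\circ$ is affine, $H^1(\cC,\cN)$ is the quotient of the module of polar parts of $\cN$ at $\infty$ by the image of $H^0(\cC^\circ,\cN)$. By (\ref{seq}) this module is generated over $\C[h]$ by two families of elements. The elements $\kappa^{-j}D_i$, $j\geq1$, have positive weights. The others are lifts of $\kappa^{1-2g-n}$, $n\ge0$, and have weights $n-N$. Multiplication by any $h_i$ makes the weight positive. So the polar parts of weight $n-N\le0$ form a line if $n\geq0$ and vanish if $n<0$.

Let $n\in\Gamma\setminus\{0\}$. The Hamiltonian field $\xi$ of $m_n$ has weight $n-N$. On $C_0$ we have $\xi(F)=\pm v(m_n)=\pm nk^{2g-1+n}$. Hence the polar part of $\xi$ spans this line. \qed

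\begin{lem}\label{l2}
Let $w\le0$. The space $H^0(\cC,\wedge^2\cN)_w$ is zero unless $w=-N$, and its dimension is at most one.
\end{lem}

By Lemma \ref{basis} a section of weight $w$ has the form
$$\beta=f\,\partial_\lambda\wedge\partial_\mu+\sum_{n\text{ gap}}\xi_n\wedge D_n,\qquad \xi_{2g-1}=0 .$$
Here $f\in\C[\lambda,\mu]$ has weight $d=w+N\le N$, and $\xi_n$ is a vector field of weight $w-n<0$ on $\C^2$. Contracting with $\phi$ and using (\ref{rel}), we get
$$\sum_{n\text{ gap}}\big(\xi_n(F)-f\,m_{2g-1-n}\big)D_n .$$
By (\ref{seq}) each coefficient has a pole of order at most $2g-2$ at $\infty$. On $C_0$ the coefficient of $D_n$ is a multiple of $k^{2g-1+d-n}$. Therefore
\begin{equation}\label{cond}
\xi_n(F)=f\,m_{2g-1-n}\ \text{ on $C_0$ for every gap } n\le d .
\end{equation}
For $n>d$ we have $\xi_n=0$ by (\ref{plane}). If $f=0$, the remaining $\xi_n$ are tangent to $C_0$ and also vanish. So $\beta$ is determined by $f$.

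It remains to exclude the case $f\neq0$, $d>0$. In this case $d\in\Gamma$, and $f$ is nonzero on $C_0$ because $d<pq$. By (\ref{cond}), $\xi_n\neq0$ for every gap $n\le d$. Hence $d<2g-1$, and $d-n\in\Gamma\setminus\{0\}$ for all these gaps.

Let $a<b$ be the numbers $p,q$ in increasing order. If $a=2$, then $d<b-2$. So $d$ is even and $d-1\notin\Gamma$, a contradiction. If $a\geq3$, then $1$ and $2$ are gaps, so $d-2,d-1,d$ all lie in $\Gamma\cap(0,N]$. This set consists of $b$, $a+b$ and multiples of $a$. Three consecutive integers contain at most one multiple of $a$ and at most one of $b,a+b$. This is again a contradiction. \qed

\medskip
Part (a) of Theorem \ref{coh} follows from (\ref{in0}) and Lemma \ref{l0}. Part (b) follows from (\ref{in1}) and Lemmas \ref{l1}, \ref{l2}. Notice that for $w=-N$ the right side of (\ref{in1}) is at most $2$, and the constants contribute $1$ to the left side.

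\section{Residues. Painlev\'e test.}

Let $L=[D,\cdot\,]$. This operator raises weights by one. It acts on $H^1(X,T)$ and on the sheaf $\Pi=T(*\Theta)/T$ of polar parts along $\Theta$. There is an exact sequence
\begin{equation}\label{polar}
0\to H^0(X,T)_w\to\cV_w\to H^0(X,\Pi)_w\to H^1(X,T)_w .
\end{equation}
We write $[\eta]$ for the class of a polar part $\eta$.

Since $\Theta$ contains no orbit, $D$ is transversal to each of its components at a general point. Near one such point of each component we fix analytic coordinates $(s,z)\in\C\times\C^{2g-1}$ with $D=\partial/\partial s$ and $\Theta=\{s=0\}$.

Let $\delta(\tau)=\sum_{j\le l}\tau^j\delta_j$ be a polynomial whose coefficients are polynomial vector fields on $Z$, or sections of $\Pi$. We call it {\it admissible} if in each of these charts
$$\operatorname*{Res}_{s=0}\ \sum_j(s+\tau_0)^j\delta_j(s,z)\,ds=0\quad\text{for all $z$ and all }\tau_0\in\C .$$
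The residue is taken componentwise.

\begin{lem}\label{prim}
A polynomial $\delta\in H^0(X,\Pi)[\tau]$ is admissible if and only if $\delta=(\partial_\tau+L)\eta$ for some $\eta\in H^0(X,\Pi)[\tau]$. Such an $\eta$ is unique and has the same degree as $\delta$.
\end{lem}

After the substitution $\tau=s+\tau_0$ the operator $\partial_\tau+L$ becomes $d/ds$, so its image consists of admissible polynomials. At the generic point of a component of $\Theta$, the operator $L$ maps leading terms of poles of order $j\geq 1$ bijectively to leading terms of poles of order $j+1$. So $L$ is injective on $\Pi$. This gives uniqueness and the statement about degrees.

Let $\delta$ be admissible. Its top coefficient $\delta_l$ has zero residue. Hence $\delta_l=L\eta_l$ for a polar part $\eta_l$ defined at the generic points of $\Theta$. We claim that $\eta_l$ is a global section of $\Pi$. Let $\mathcal J\subset\cO_X$ be the ideal of functions $f$ such that $f\eta_l\in\Pi$. For such $f$ we have
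$$(Df)\eta_l=L(f\eta_l)-f\delta_l\in\Pi .$$
Thus $\mathcal J$ is $D$-stable, and its zero set is a union of orbits contained in $\Theta$. So this set is empty, which proves the claim. Now subtract $(\partial_\tau+L)(\tau^l\eta_l)$ from $\delta$ and use induction on $l$. \qed

\medskip
For an admissible field $\xi\in\cV_w$, independent of $\tau$, put $c(\xi)=[\eta]\in H^1(X,T)_{w-1}$, where $L\eta$ is the polar part of $\xi$.

\begin{lem}\label{class}
(a) We have $Lc(\xi)=0$. If $c(\xi)=0$, then $\xi\in L\cV_{w-1}+H^0(X,T)_w$.

(b) Suppose $\xi\in\cV_w$ is the coefficient of $\tau^l$ in an admissible polynomial of degree at most $l$ whose coefficients are polynomial vector fields. Then $c(\xi)\in L^lH^1(X,T)_{w-1-l}$.
\end{lem}

Part (a) follows from (\ref{polar}). For (b), take $\eta(\tau)$ as in Lemma \ref{prim}. By (\ref{polar}) we have $(\partial_\tau+L)[\eta(\tau)]=0$. Hence $c(\xi)=[\eta_l]=(-L)^l[\eta_0]/l!$. \qed

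\medskip
We now relate admissibility to the Painlev\'e property. To rescale (\ref{sys}) at a point $x_1$, put $x=x_1+\varepsilon\tau$ and replace $y_i$ by $\varepsilon^{-w_i}y_i$. We get
\begin{equation}\label{resc}
\frac{dy}{d\tau}=V^\varepsilon(\tau)=\sum_w\varepsilon^{1-w}V_w(x_1+\varepsilon\tau).
\end{equation}

\begin{lem}\label{test}
Let $V$ and $W$ be systems with dominant part $D$ and with the Painlev\'e property near $x_1$. If $V^\varepsilon-W^\varepsilon=\varepsilon^m\delta(\tau)+O(\varepsilon^{m+1})$, then $\delta$ is admissible.
\end{lem}

For $\varepsilon=0$ both systems have the solution $s=\tau-\tau_0$, $z=\text{const}$. It stays in $Z$ along a small circle around $\tau_0$. For small $\varepsilon$, the solutions of the two systems with the same initial value continue along this circle, and both return to this value. In the coordinates $(s,z)$ the field $D$ is constant. So the difference of the two solutions after one turn is
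$$\varepsilon^m\oint\sum_j\tau^j\delta_j(\tau-\tau_0,z)\,d\tau+O(\varepsilon^{m+1}).$$
Hence the integral vanishes. \qed

\medskip
The next theorem shows that quantum curves realize all the deformations allowed by Theorem \ref{coh}.

\begin{thm}\label{KS}
(a) For every gap $n<N$ the field $\zeta_n$ is admissible and $c_n=c(\zeta_n)\neq0$. Hence $c_n$ spans $H^1(X,T)_{n-N}$, and $L$ vanishes on $H^1(X,T)_w$ for $-N<w\le0$.

(b) The operator $L$ is injective on $H^1(X,T)_{-N}$.
\end{thm}

The projection of $\cX$ to the space of the $t_n$ is flat, so it is smooth along $X$. Consider the coordinate field $\partial/\partial t_n$ of $\cM$ along $Z$. Its differences from local regular lifts of $\partial/\partial t_n$ to $\cX$ are tangent to $X$ and define a section $\eta$ of $\Pi$. The field $D(t)$ is regular on $\cX$, and its bracket with $\partial/\partial t_n$ along $Z$ is $-\zeta_n$. So the polar part of $\zeta_n$ is $-L\eta$. Thus $\zeta_n$ is admissible and $c_n=-[\eta]$.

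Suppose that $c_n=0$. Then $\partial/\partial t_n$ has a lift $\nu$ of weight $n-N$ that is regular along all of $X$. Differentiating the universal sheaf of $\cX$ along $\nu$, we get a first order deformation of $\cF$ on $X\times\C^2$. By (\ref{FM}) its class lies in $H^0(\cC^\circ,\cN)_{n-N}$. This space is zero by Lemma \ref{basis} and (\ref{plane}), because $n\notin\Gamma$.

So the deformation is trivial and does not change the Fitting ideal $(F)$. This means that $F$ divides
$$\nu(F)=m_{2g-1+n}+\sum_{j\text{ gap}}\nu(h_j)\,m_{2g-1-j}.$$
But this is a nonzero polynomial of degree less than $q$ in $\mu$. Hence $c_n\ne0$. The rest of (a) follows from Theorem \ref{coh} and Lemma \ref{class}(a).

To prove (b), compare $D$ with the string equation in which $\hbar=1$, $t_1=x$ and the other $t_n$ vanish. By Theorem \ref{mero} and Lemma \ref{test} at $x_1=0$, the polynomial $\tau\zeta_1+E$ is admissible. By Lemma \ref{class}(b) the nonzero class $c_1$ lies in $LH^1(X,T)_{-N}$. Since $\dim H^1(X,T)_{-N}\le1$, this proves (b). \qed

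\section{Uniqueness of quantization}

We now complete the proof of Theorem \ref{main}. Let $V$ be a system (\ref{sys}) with the Painlev\'e property. We normalize its components in order of decreasing weight, shrinking the disc when necessary.

\medskip
{\it The dominant part.} In each chart $(s,z)$ fix a small circle as in Lemma \ref{test} and a small closed ball of initial values. Let $\Sigma$ be the set of fields in $\cV_1$ near $D$ whose solutions with these initial values close up along these circles. It is defined by holomorphic equations. By the computation in Lemma \ref{test}, the common kernel of their differentials at $D$ consists of admissible fields.

We have $H^1(X,T)_0=0$ because $N\in\Gamma$, and $H^0(X,T)_1$ is spanned by $D=-L\cE$. By Lemma \ref{class}(a) the common kernel lies in $L\cV_0$. So the germ of $\Sigma$ lies in a submanifold of dimension at most $\dim L\cV_0$. On the other hand, $\Sigma$ contains the local orbit of $D$ under the group of graded automorphisms of $Z$. This orbit is a submanifold with tangent space $L\cV_0$. Hence the germ of $\Sigma$ coincides with it.

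Choose $\mathcal U$ so small that the orbit map has a holomorphic section over $\Sigma\cap\mathcal U$. Suppose $V_1(x_0)\in\mathcal U$. Letting $\varepsilon\to0$ in (\ref{resc}), we see that $V_1(x_1)\in\Sigma$ for all $x_1$ near $x_0$. So a graded substitution, holomorphic in $x$, makes $V_1=D$.

\medskip
We shall use two further kinds of equivalence. First, let $w\le0$ and $\eta(x)\in\cV_{w-1}$. The field $\eta(x)$ lowers weights, so its flow is polynomial. The substitution $\exp(\pm\eta(x))$, with the appropriate sign, subtracts $L\eta(x)$ from $V_w$ and changes only terms of lower weight otherwise. Second, a term $b(x)\cE$ in $V_0$ is removed by the substitution $y_i=\rho^{w_i}\tilde y_i$, $d\tilde x=\rho\,dx$, where $\rho'/\rho=b$. This preserves $V_1=D$ and divides the rest of $V_0$ by $\rho$.

\medskip
{\it The constants $t_{N-1},\dots,t_2$.} Let $1\le n<N$ and $w=n+1-N$. Suppose that we have found constants $t$, with $t_j=0$ for $j\le n$ and for $j\in\Gamma$, such that $V-D(t)$ has weight at most $w$. For $n=N-1$ this holds with $t=0$.

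By Theorem \ref{mero} and Lemma \ref{test}, the component $\xi(x)$ of weight $w$ of $V-D(t)$ is admissible for every $x$. By Theorems \ref{coh}, \ref{KS} and Lemma \ref{class}(a),
$$\xi(x)=a(x)\zeta_n+L\eta(x)+b(x)\cE ,$$
where $a=0$ if $n\in\Gamma$ and $b=0$ if $w<0$. All the spaces involved are finite-dimensional, so $a,\eta,b$ can be chosen holomorphic. After an equivalence,
\begin{equation}\label{step}
V=D(t)+a(x)\zeta_n+\text{terms of weight less than }w .
\end{equation}

Let $n\geq2$ be a gap. Fix $x_1$, and let $W$ be the system $D(t)$ with $t_n$ replaced by $a(x_1)$. Rescaling at $x_1$ gives
$$V^\varepsilon-W^\varepsilon=\varepsilon^{2-w}\big(a'(x_1)\,\tau\zeta_n+\xi_1\big)+O(\varepsilon^{3-w}),\qquad \xi_1\in\cV_{w-1}.$$
By Lemmas \ref{test} and \ref{class}(b), $a'(x_1)c_n\in LH^1(X,T)_{n-1-N}$. This space is zero by Theorem \ref{KS}(a). So $a$ is constant. For every $n\geq2$ we can therefore put $t_n=a$ and pass from $n$ to $n-1$.

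\medskip
{\it The constant $\hbar$.} We arrive at (\ref{step}) with $n=1$. Put $t(x)=(a(x),t_2,\dots,t_{N-1})$ and
$$W_a=D(t(x))+a'(x)E(t(x)).$$
Then $V-W_a$ has weight at most $1-N$. Fix $x_1$, and let $W$ be the string equation with the same $t_2,\dots,t_{N-1}$ and with
$$\hbar=a'(x_1),\qquad t_1=a(x_1)+a'(x_1)(x-x_1).$$
Rescaling at $x_1$ gives
\begin{equation}\label{second}
W_a^\varepsilon-W^\varepsilon=\varepsilon^{N+1}a''(x_1)\Big(\frac{\tau^2}{2}\zeta_1+\tau E\Big)+O(\varepsilon^{N+2}).
\end{equation}
Hence $V^\varepsilon-W^\varepsilon=\varepsilon^N\xi(x_1)+O(\varepsilon^{N+1})$, where $\xi$ is the component of weight $1-N$ of $V-W_a$. So $\xi(x_1)$ is admissible. Its class lies in the kernel of $L$ on $H^1(X,T)_{-N}$, which is zero by Theorem \ref{KS}(b). Thus $\xi(x)=L\eta(x)$, and an equivalence removes this term.

Now $V-W_a$ has weight at most $-N$. By (\ref{second}) and Lemma \ref{test}, the polynomial
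$$a''(x_1)\Big(\frac{\tau^2}{2}\zeta_1+\tau E\Big)+\xi_2$$
is admissible for some $\xi_2\in\cV_{-N}$. By Lemma \ref{class}(b), $a''(x_1)c_1\in L^2H^1(X,T)_{-N-1}=0$. Therefore $a(x)=\hbar x+\text{const}$ for a constant $\hbar$, and $W_a$ is itself a string equation.

\medskip
{\it The remaining terms.} Suppose $V-W_a$ has weight at most $w\le-N$. Its component of weight $w$ is admissible by Lemma \ref{test}. Both $H^1(X,T)_{w-1}$ and $H^0(X,T)_w$ vanish, so this component equals $L\eta(x)$ and can be removed. Since $\cV_w=0$ for $w\ll0$, we reach $V=W_a$ after finitely many steps. This proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{ADM} N. Addington, W. Donovan, C. Meachan, Moduli spaces of torsion sheaves on K3 surfaces and derived equivalences, J. London Math. Soc. 93 (2016).

\bibitem{AvM} M. Adler, P. van Moerbeke, The complex geometry of the Kowalewski--Painlev\'e analysis, Invent. Math. 97 (1989).

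\bibitem{AIK} A. Altman, A. Iarrobino, S. Kleiman, Irreducibility of the compactified Jacobian, in Real and Complex Singularities (Oslo, 1976), 1977.

\bibitem{AK} A. Altman, S. Kleiman, Compactifying the Picard scheme, Adv. Math. 35 (1980).

\bibitem{Ar} D. Arinkin, Autoduality of compactified Jacobians for curves with plane singularities, J. Algebraic Geom. 22 (2013), arXiv:1001.3868.

\bibitem{BS} R. Beals, D. Sattinger, Integrable systems and isomonodromy deformations, Physica D 65 (1993).

\bibitem{Be} A. Beauville, Jacobiennes des courbes spectrales et syst\`emes hamiltoniens compl\`etement int\'egrables, Acta Math. 164 (1990).

\bibitem{Ch} H. Chiba, Kovalevskaya exponents and the space of initial conditions of a quasi-homogeneous vector field, arXiv:1407.1511.

\bibitem{Co} C. Cosgrove, Higher-order Painlev\'e equations in the polynomial class I. Bureau symbol P2, Stud. Appl. Math. 104 (2000).

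\bibitem{Dou} M. Douglas, Strings in less than one dimension and the generalized KdV hierarchies, Phys. Lett. B 238 (1990).

\bibitem{Kr} I. Krichever, Integration of nonlinear equations by the methods of algebraic geometry, Funct. Anal. Appl. 11 (1977).

\bibitem{Mal} B. Malgrange, Sur les d\'eformations isomonodromiques I, II, in Math\'ematique et Physique, Progr. Math. 37, Birkh\"auser, 1983.

\bibitem{MSY} D. Maulik, J. Shen, Q. Yin, Perverse filtrations and Fourier transforms, arXiv:2308.13160.

\bibitem{Mo} G. Moore, Geometry of the string equations, Comm. Math. Phys. 133 (1990).

\bibitem{MJ} U. Mu\u{g}an, F. Jrad, Painlev\'e test and the first Painlev\'e hierarchy, J. Phys. A 32 (1999).

\bibitem{Mum} D. Mumford, An algebro-geometric construction of commuting operators and of solutions to the Toda lattice equation, Korteweg--de Vries equation and related non-linear equations, Proc. Int. Symp. on Algebraic Geometry (Kyoto, 1977).

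\bibitem{NR} M. S. Narasimhan, S. Ramanan, Deformations of the moduli space of vector bundles over an algebraic curve, Ann. of Math. 101 (1975).

\bibitem{Pa} P. Painlev\'e, M\'emoire sur les \'equations diff\'erentielles dont l'int\'egrale g\'en\'erale est uniforme, Bull. Soc. Math. France 28 (1900).

\bibitem{STT} M.-H. Saito, T. Takebe, H. Terajima, Deformation of Okamoto--Painlev\'e pairs and Painlev\'e equations, J. Algebraic Geom. 11 (2002).

\bibitem{Sch} A. Schwarz, Quantum curves, Comm. Math. Phys. 338 (2015).

\bibitem{SW} G. Segal, G. Wilson, Loop groups and equations of KdV type, Publ. Math. IH\'ES 61 (1985).

\bibitem{So} S. Sobolevsky, Painlev\'e classification of polynomial ordinary differential equations of arbitrary order and second degree, arXiv:1410.2649.

\bibitem{Wa} W. Wasow, Asymptotic Expansions for Ordinary Differential Equations, Interscience, 1965.

\end{thebibliography}

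\end{document}
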